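\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\g}{\mathbf{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}

\begin{document}

\title{Front evolution: finite time singularities for the miscible Hele-Shaw and Muskat problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an incompressible mixture of variable density and viscosity that moves by Darcy's law, in two or three dimensions, with no diffusion and no source. We prove that if a planar front violates the Rayleigh-Taylor condition at one height, then it has arbitrarily small smooth perturbations that become singular in finite time. For a perturbation of size $\ep$ this happens before time $(\log 1/\ep)^3$. The viscosity law is arbitrary and gravity may be absent, so the result covers the viscous fingering of Saffman and Taylor.
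\end{abstract}

\section{Introduction}

The composition $\rho=\rho(x,t)$ of a mixture of two fluids in a porous medium or in a Hele-Shaw cell obeys, when diffusion is neglected, the system
\begin{equation}\label{system}
\rho_t+v\cdot\nabla\rho=0,\qquad \frac{\mu(\rho)}{\kappa}\,v=-\nabla p-\mathrm{g}\rho\,e,\qquad \nabla\cdot v=0 .
\end{equation}
Here $x\in\R^d$ with $d=2$ or $3$, $e=e_d$ is the vertical unit vector, $\kappa>0$ is the permeability and $\mathrm{g}\ge0$ is gravity. We call $\rho$ the density, although for $\mathrm g=0$ it is only a concentration. The viscosity $\mu$ is any smooth function that is bounded together with all its derivatives and has a positive infimum.

For each speed $U\in\R$ the system has the planar fronts
$$\rho=\rho_s(x_d-Ut),\qquad v=Ue .$$
We assume only that $\rho_s$ is smooth and that its derivatives of positive order are bounded. The Rayleigh-Taylor function of the front is
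\begin{equation}\label{sigmas}
\sigma_s(y)=-\Big(\mathrm g+\frac U\kappa\,\mu'(\rho_s(y))\Big)\rho_s'(y).
\end{equation}
If the front joins a lower fluid $(\mu^2,\rho^2)$ to an upper fluid $(\mu^1,\rho^1)$, then
$$\int_\R\sigma_s\,dy=\frac{\mu^2-\mu^1}{\kappa}U+\mathrm g(\rho^2-\rho^1),$$
which is the quantity whose sign decides the stability of a sharp interface \cite{Muskat,ST}. For sharp interfaces, C\'ordoba, C\'ordoba and Gancedo \cite{CCG} proved local existence in Sobolev spaces, with jumps in both density and viscosity, when the Rayleigh-Taylor function is positive. With the opposite sign the contour equation is ill-posed \cite{SCH}, and the sign can be lost during the evolution \cite{CCFGL}. Smooth fronts do not suffer from ill-posedness, because \eqref{system} can be solved locally whatever the sign of $\sigma_s$. They are therefore the natural setting in which to ask where the instability leads (see \cite{Homsy} for the physics). The question is whether it only creates finer and finer fingers, or whether it can destroy the solution in finite time.

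What is known concerns constant viscosity, when \eqref{system} is the incompressible porous media equation \cite{CGO}. The stable linear stratification is asymptotically stable \cite{Elgindi}. Kiselev and Yao \cite{KY} obtained growth of derivatives in infinite time. Banihashemi, Mohammadkhani and Nguyen \cite{BMN} proved nonlinear instability when $\sup\rho_s'>0$, in a channel and, under a gap condition, in $\T\times\R$. Singularities were constructed with a smooth source by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. After the work \cite{OAI} on the Euler equations, Zheng \cite{Zheng} and Dai \cite{Dai} removed the source on $\T^2$. In all these works the velocity is a fixed singular integral of $\rho$ and the motion is driven by gravity. We know of no earlier singularity for smooth solutions with variable viscosity.

We work in $\Omega=\T^{d-1}\times\R$, where $\T=\R/2\pi\Z$, or in $\Omega=\R^d$. A solution is called \emph{smooth} if the differences between its density, velocity and pressure gradient and those of the front are $C^\infty$ in time with values in $H^j(\Omega)$ for every $j$. Our main result says that the failure of the Rayleigh-Taylor condition at a single height already produces singularities arbitrarily close to the front.

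\begin{thm}\label{main}
Let $\Omega=\T^{d-1}\times\R$, $k\ge5$, and suppose that $\sigma_s(y_0)<0$ for some $y_0$. For every small enough $\ep>0$ there are a time $T_*\le(\log 1/\ep)^3$ and a smooth solution of \eqref{system} on $[0,T_*)$ such that
$$\|\rho(0)-\rho_s\|_{H^k}\le\ep,\qquad \lim_{t\to T_*}\|\nabla\rho(t)\|_{L^\infty}=\infty,\qquad \int_0^{T_*}\|\nabla v(t)\|_{L^\infty}dt=\infty .$$
On $[0,T_*)$ this solution satisfies $\inf\rho_s\le\rho\le\sup\rho_s$ and
$$\|\rho(t)-\rho_s(x_d-Ut)\|_{C^\al}\le C_\al\,\ep^{1-\al}\qquad\text{for all }0<\al<1 .$$
There is a finite set outside any neighborhood of which all the spatial derivatives of $\rho$ stay bounded.

If in addition $\sigma_s\le0$ everywhere, this set can be taken to be one point, and the statement also holds in $\Omega=\R^d$.
\end{thm}

For $\mathrm g=0$ the hypothesis says that somewhere a less viscous fluid pushes a more viscous one. Notice that the singularity appears while the front is still almost flat. The sign of $\sigma_s$ can also be recovered from the time of existence.

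\begin{thm}\label{life}
Let $\Omega=\T^{d-1}\times\R$ and $k\ge5$. Let $T(\ep)$ be the infimum of the lifespans of the smooth solutions with $\|\rho(0)-\rho_s\|_{H^k}\le\ep$. There is $c>0$ such that, for small $\ep$,
\begin{align*}
&c\log (1/\ep)\le T(\ep)\le(\log 1/\ep)^3&&\text{if $\sigma_s<0$ somewhere},\\
&T(\ep)\ge\ep^{-c}&&\text{if $\sigma_s\ge0$ everywhere}.
\end{align*}
\end{thm}

We do not claim that the exponent $3$ is optimal or that the singular solutions are stable.

\begin{rem}
Suppose that $\mathrm g\rho+U\mu(\rho)/\kappa$ is not monotone between $\rho^1$ and $\rho^2$. Then theorem \ref{main} applies to every smooth front joining these states, even when the sharp interface satisfies the Rayleigh-Taylor condition. The gap between the two stability criteria was noticed by Dumor\'e \cite{Dumore}.
\end{rem}

The solution is built from a sequence of localized oscillations, each amplified by the previous one. This scheme is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. The use of an exact unforced solution at every stage comes from \cite{OAI}. Nearly vertical parent layers and an asymmetric periodic profile appear in \cite{Zheng}, where the non-oscillatory corrections are selected by a terminal problem and the pressure Hessian is bounded on one side. The equations for a short wave along a trajectory are in the spirit of \cite{LH}.

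We add three ingredients. The first is that a flow which is unstable satisfies the Rayleigh-Taylor condition backward in time. We attach to any solution an effective gravity $\g$, which depends on the velocity, and the function $\sigma=-\g\cdot\nabla\rho$. As in \cite{CCG}, the worst term in the energy estimate then has a sign, and we solve every equation from the final time. The energy is a version of the available potential energy \cite{HM}. The second is a localization, by a short horizontal period and an exponential weight, which neutralizes the stable parts of the front over long times. The third is a renormalization of the dynamics along one trajectory, in a frame attached to $\g$. It has an explicit fixed point which does not depend on $\mu$ and which can be reached from the front itself.

The paper is organized as follows. In section 2 we fix the equations and the norms, and in section 3 we estimate the operator which solves Darcy's law. In sections 4 and 5 we show that the linearized and the nonlinear equations can be solved backward with a loss $e^{CK}$, where
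$$K=\int_0^T\Big(\|\nabla v\|_{L^\infty}+\sup\big(|\g||\nabla\rho|+\sigma\big)\Big)dt$$
and the supremum is taken near the unstable height. The much larger quantity $\int\|\nabla\rho\|_{L^\infty}dt$ does not appear in the exponent. In section 6 we add to a solution a wave of frequency $\la$, for $\log\la\gg K$. In section 7 we find, on a layer whose tilt is of order $\phi\ll1$, a wave with
$$\text{contribution to }K\le C\phi^{-13/10},\qquad\text{amplification}\ge\exp(c\phi^{-3/2}),$$
which creates a layer of the same kind with tilt $\phi^{11/10}$. The choice $\log\la=\phi^{-7/5}$ lies between these two bounds, and in section 8 we iterate it and prove the theorems. The appendix contains the local theory.

\section{The evolution equation}

We pass to the frame that moves with the front, absorb $\kappa$ in $\mu$, and subtract the pressure of the front. With $\beta(\rho)=\mathrm g\rho+U\mu(\rho)$ the system becomes
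\begin{gather}
\rho_t+v\cdot\nabla\rho=0,\label{transport}\\
\mu(\rho)v+\nabla p=-\big(\beta(\rho)-\beta(\rho_s)\big)e,\qquad\nabla\cdot v=0.\label{darcy}
\end{gather}
Now $\rho_s=\rho_s(x_d)$ is a steady state and $\sigma_s=-\beta'(\rho_s)\rho_s'$. About $\beta$ we shall only use that its derivatives of positive order are bounded. We write
$$\varrho=\rho-\rho_s,\qquad D_t=\partial_t+v\cdot\nabla,\qquad \mu_0=\inf\mu,\qquad (\nabla v)_{ij}=\partial_jv_i .$$
In an equation of the form $\mu u+\nabla q=H$, $\nabla\cdot u=0$, it is always understood that $u,\nabla q\in L^2$. By the Lax-Milgram lemma it has a unique solution $u$ for each $H\in L^2$. Thus \eqref{darcy} assigns a velocity to each density. The next fact is standard (see the appendix).

\begin{prop}\label{local}
Data with $\varrho\in\bigcap_jH^j$ give a unique smooth solution of \eqref{transport}-\eqref{darcy}, forward and backward in time. It can be continued as long as $\|\varrho\|_{H^5}$ is bounded. While $\|\varrho\|_{H^5}\le1$ one has $|\frac d{dt}\|\varrho\|^2_{H^5}|\le C\|\varrho\|^2_{H^5}$.
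\end{prop}

The linearized system, with sources $F$ and $H$, is
\begin{equation}\label{lin}
D_tr+u\cdot\nabla\rho=F,\qquad \mu(\rho)u+\nabla q=-r\g+H,\qquad\nabla\cdot u=0,
\end{equation}
where the effective gravity is
$$\g=\beta'(\rho)e+\mu'(\rho)v .$$
We put
$$\sigma=-\g\cdot\nabla\rho,\qquad \cD=|\g||\nabla\rho|+\sigma\ge0 .$$
For the front $\sigma=\sigma_s$, and $\cD=0$ wherever $\sigma_s\le0$.

Let us translate so that $y_0=0$, and fix $y_*>0$ with $\sigma_s<0$ on $[-2y_*,2y_*]$. The \emph{core} is the set $\Omega_0=\{|x_d|<y_*\}$. Constants $C,c>0$ may depend on $\mu,\beta,\rho_s,y_*$ and on the orders of differentiation or expansion involved, and on nothing else. We let $L$ be a large parameter, and all time intervals are contained in $[0,L]$. There are two settings.

\emph{Case I (any profile).} We choose $h\in[L^{-3},L^{-2}]$ with $2\pi/h\in\Z$ and work in $(\R/h\Z)^{d-1}\times\R$. Solutions there are also solutions in $\T^{d-1}\times\R$. We fix a smooth $\zeta=\zeta(x_d)$ with $0\le\zeta\le1$, $\zeta=0$ in the core and $\zeta=1$ for $|x_d|\ge2y_*$.

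\emph{Case II ($\sigma_s\le0$ everywhere).} We work in $\Omega$ and put $\zeta=0$. In this case sections 2 to 5 also apply without assuming $\sigma_s(0)<0$, if the core is taken to be empty.

A density $\rho$ on $[0,T]$, with $\varrho\in C^\infty([0,T];H^j)$ for all $j$, need not solve \eqref{transport}. Let $v$ be its velocity and $f=D_t\rho$ its residual. We call $\rho$ \emph{admissible} if
$$\cN(\rho):=\sup|\varrho|+\sup|v|+\sup|D_tv|+\sup|f|+\sup|\nabla f|+\sup_{x\notin\Omega_0}|\nabla\varrho|\le L^{-2},$$
the suprema being taken in space and time. In that case
\begin{equation}\label{adm}
|\g|\le C,\quad|D_t\g|\le CL^{-2},\qquad |\g|\ge c\ \text{ in }\Omega_0,\qquad|\nabla\rho|\le C,\ \ \cD\le\cD_0\ \text{ outside }\Omega_0,
\end{equation}
for a constant $\cD_0$. No bound is imposed on the gradients in the core. We define
\begin{equation}\label{cost}
\cK(t)=\|\nabla v(t)\|_{L^\infty}+\sup_{\{\zeta<1\}}\cD(\cdot,t),\qquad K(\rho)=\int_0^T\cK(t)\,dt .
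\end{equation}
In both cases $K(\rho_s)=0$.

Our norms carry the weight $e^\Phi$, where $\Phi=(2\cD_0/\mu_0)\,t\,\zeta(x_d)$:
$$\|f\|_k=\sum_{|\al|\le k}\|e^\Phi\partial_x^\al f\|_{L^2},\qquad \tn f_k=\sup_{0\le t\le T}\sum_{i=0}^k\|\partial_t^if\|_{k-i}.$$
We have $\Phi\ge0$, the derivatives of $\Phi$ are $O(L)$, the period is at least $L^{-3}$, and $d\le3$. Hence the Sobolev inequalities give $\|f\|_{L^\infty}\le L^C\|f\|_2$ and
\begin{equation}\label{prod}
\|f_1f_2\|_j\le L^C\|f_1\|_{j_1}\|f_2\|_{j_2}\qquad\text{if }j_1,j_2\ge j\text{ and }j_1+j_2\ge j+2 .
\end{equation}
By the chain rule, $\|\mu(\rho)-\mu(\rho_s)\|_k\le(L+\|\varrho\|_k)^C\|\varrho\|_k$ for $k\ge3$. The same holds for $\beta$, for the derivatives of $\mu$ and $\beta$, and in the norms $\tn\cdot_k$.

Finally, we say that a nondecreasing sequence $B=(B_k)_{k\ge0}$ \emph{controls} $\rho$ if
$$B_0\ge L+e^{K(\rho)},\qquad B_k\ge\tn\varrho_k+\tn v_k\quad\text{for all }k.$$
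Given $B$, we write $X\prec Y$ when $X\le(B_C)^CY$ for an integer constant $C$.

\section{The basic operator}

We estimate here the operator $H\mapsto u$ defined by
\begin{equation}\label{basic}
\mu(\rho)u+\nabla q=H,\qquad\nabla\cdot u=0 .
\end{equation}
Because the period is short, the weight barely affects the orthogonality of $u$ and $\nabla q$.

\begin{lemma}\label{orth}
If $u,\nabla q\in L^2$ and $\nabla\cdot u=0$, then
$$\Big|\int e^{2\Phi}u\cdot\nabla q\Big|\le\frac CL\,\|u\|_0\,\|\mathbf 1_{\{x\notin\Omega_0\}}\nabla q\|_0 .$$
\end{lemma}

Proof: In case II the integral is zero. In case I the horizontal mean of $u_d$ does not depend on $x_d$ and is square integrable, so it vanishes. We may therefore replace $q$ by $q^\circ$, its difference with its horizontal mean. On each horizontal slice $\|q^\circ\|_{L^2}\le Ch\|\nabla q\|_{L^2}$. In particular $q^\circ\in H^1$, and the integral equals $-2\int e^{2\Phi}q^\circ u_d\,\partial_d\Phi$. Now $\partial_d\Phi$ vanishes in the core and $h|\partial_d\Phi|\le C/L$. q.e.d.

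\begin{lemma}\label{ell}
Let $k\ge3$ and $0\le j\le k$. The solution of \eqref{basic} satisfies
$$\|u\|_j\le(L+\|\varrho\|_k)^C\|H\|_j,\qquad\tn u_k\le(L+\tn\varrho_k)^C\tn H_k .$$
\end{lemma}

Proof: Multiplying by $e^{2\Phi}u$ and using lemma \ref{orth} we get
$$\mu_0\|u\|_0^2\le\|H\|_0\|u\|_0+CL^{-1}\|u\|_0(\|H\|_0+\|u\|_0).$$
Since $L$ is large, this is the case $j=0$. If $|\al|=j\ge1$, then $\partial^\al u$ solves \eqref{basic} with right hand side $\partial^\al H-[\partial^\al,\mu(\rho)]u$, as one justifies with difference quotients. The commutator is a sum of products of $i\ge1$ derivatives of $\mu(\rho)$ and $j-i$ derivatives of $u$. We split off $\mu(\rho_s)$, whose derivatives are bounded, and apply \eqref{prod} with indices $k-i$ and $i-1$. This bounds the commutator by $(L+\|\varrho\|_k)^C\|u\|_{j-1}$, and the first estimate follows by induction.

Likewise $\partial_t^iu$ solves \eqref{basic} with right hand side $\partial_t^iH-[\partial_t^i,\mu(\rho)]u$. The first estimate with $j=k-i$, together with \eqref{prod} and induction on $i$, gives the second one. q.e.d.

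\section{Estimates on the linearized equation}

\subsection{The sign of $\sigma$}

For an admissible density we introduce the Lipschitz functions
$$\Gamma=\max(|\g|,L^{-1}),\qquad S=\max(|\nabla\rho|,L^{-1}),\qquad a=e^{2\Phi}\,\Gamma/S .$$

\begin{lemma}\label{energy}
Let $\rho$ be admissible, let $(r,u)$ be a smooth solution of \eqref{lin}, and put $E=\int ar^2dx$. Then
$$-\frac{dE}{dt}\le C\Big(\cK(t)+\frac1L\Big)E+C\|H\|_0^2-2\int arF .$$
\end{lemma}

Proof: Let $z=(\Gamma/S)\nabla\rho-\g$, so that $a\nabla\rho=e^{2\Phi}(\g+z)$. Using $\nabla\cdot v=0$ and $-r\g=\mu u+\nabla q-H$ we obtain
$$\frac{dE}{dt}=2\int arF+2\int e^{2\Phi}\mu|u|^2+I_1+I_2+I_3,$$
where
$$I_1=\int(D_ta)\,r^2,\qquad I_2=2\int e^{2\Phi}u\cdot(\nabla q-H),\qquad I_3=-2\int e^{2\Phi}r\,u\cdot z .$$

The identity $D_t\nabla\rho=-(\nabla v)^T\nabla\rho+\nabla f$ gives $|D_tS|/S\le|\nabla v|+1/L$. By admissibility, $|D_t\Gamma|/\Gamma+|v\cdot\nabla\Phi|\le C/L$. Therefore
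$$I_1\ge\frac{4\cD_0}{\mu_0}\int\zeta ar^2-\Big(\cK+\frac CL\Big)E .$$

Outside the core $\Gamma/S\ge c/L$, by \eqref{adm}. Darcy's law then gives
$$\|\mathbf 1_{\{x\notin\Omega_0\}}\nabla q\|_0\le C\big(\|u\|_0+\|H\|_0+(LE)^{1/2}\big),$$
and lemma \ref{orth} yields
$$|I_2|\le\mu_0\|u\|_0^2+C\|H\|_0^2+\frac CLE .$$

For $I_3$ we first observe that $\Gamma S\le|\g||\nabla\rho|+C/L$. If $|\g|\ge1/L$ this holds because $\g$ is bounded. If $|\g|<1/L$ the point lies outside the core, where $S\le C$. Consequently
$$\frac S\Gamma|z|^2=\frac\Gamma S|\nabla\rho|^2+\frac S\Gamma|\g|^2+2\sigma\le2(\Gamma S+\sigma)\le2\cD+\frac CL,$$
and
$$|I_3|\le\frac{\mu_0}2\|u\|_0^2+\frac2{\mu_0}\int e^{2\Phi}r^2|z|^2\le\frac{\mu_0}2\|u\|_0^2+\frac4{\mu_0}\int\cD ar^2+\frac CLE .$$
Where $\zeta=1$ we have $\cD\le\cD_0$, and this part of the last integral is compensated by $I_1$. Where $\zeta<1$ we have $\cD\le\cK$. The terms in $\|u\|_0^2$ are absorbed by $2\int e^{2\Phi}\mu|u|^2$. q.e.d.

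\subsection{Higher derivatives}

\begin{lemma}\label{linear}
Let $\rho$ be admissible and controlled by $B$, and let $k\ge3$.

(i) Let $u^\circ$ be divergence free, and let $(r,u)$ be a smooth solution on $[t_0,T]$ of \eqref{lin} with $D_t+u^\circ\cdot\nabla$ in place of $D_t$. Then
$$\sup_{[t_0,T]}\big(\|r\|_k+\|u\|_k\big)\prec Z:=\|r(T)\|_k+\sup_{[t_0,T]}\big(\|F\|_k+\|H\|_k+\|u^\circ\|_k\|r\|_k\big).$$

(ii) For smooth $F$ and $H$, the system \eqref{lin} has a unique smooth solution on $[0,T]$ with $r(T)=0$, and $\tn r_k+\tn u_k\prec\tn F_k+\tn H_k$.
\end{lemma}

Proof: We have $\Gamma/S\prec1$, $S/\Gamma\prec1$ and $|\nabla a|\prec a$. Let $0\le j\le k$ and, if $j\ge1$, assume that $\|r\|_{j-1}+\|u\|_{j-1}\prec Z$ on $[t_0,T]$. For $|\al|=j$ the pair $(\partial^\al r,\partial^\al u)$ solves \eqref{lin} with the sources
\begin{align*}
H_\al&=\partial^\al H-[\partial^\al,\mu(\rho)]u-[\partial^\al,\g]r,\\
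F_\al&=-u^\circ\cdot\nabla\partial^\al r-[\partial^\al,v\cdot\nabla]r-[\partial^\al,u^\circ\cdot\nabla]r-\big(\partial^\al(u\cdot\nabla\rho)-\partial^\al u\cdot\nabla\rho\big)+\partial^\al F .
\end{align*}
Clearly $\|H_\al\|_0\prec Z$. The terms of $[\partial^\al,v\cdot\nabla]r$ with one derivative on $v$ are bounded pointwise by $C|\nabla v||\nabla^jr|$. Its other terms, and the last three terms of $F_\al$, have norm $\prec Z$; for the commutator with $u^\circ$ this follows from \eqref{prod}. Put $E_j=\sum_{|\al|=j}\int a|\partial^\al r|^2$. The first term of $F_\al$ contributes
$$\Big|2\int a\,\partial^\al r\;u^\circ\cdot\nabla\partial^\al r\Big|=\Big|\int|\partial^\al r|^2u^\circ\cdot\nabla a\Big|\prec ZE_j^{1/2}.$$
Lemma \ref{energy} and Young's inequality now give
$$-E_j'\le C(\cK+L^{-1})E_j+(B_C)^CZ^2 .$$
Since $T\le L$ and $e^K\le B_0$, Gronwall's inequality implies $E_j\prec Z^2$. Thus $\|r\|_j\prec Z$, and $\|u\|_j\prec Z$ by lemma \ref{ell}. This proves (i).

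In (ii) the map $r\mapsto u\cdot\nabla\rho$ is affine and bounded in each $H^j$, so existence and uniqueness follow from Duhamel's formula for the transport equation. Part (i) bounds the spatial derivatives. The time derivatives of $r$ and $u$ are then obtained alternately from the first equation of \eqref{lin} and from lemma \ref{ell}. q.e.d.

\section{Estimates on $\rho(x,t)$}

Our first consequence is that a good approximate solution is close to an exact one.

\begin{lemma}\label{exact}
For each $k\ge5$ there is an integer $k_1\ge k$ with the following property. Let $\rho$ be admissible on $[0,T]$, controlled by $B$, with residual $f$. Let $r_T\in\bigcap_jH^j$, and suppose that
$$\ep_0:=\|r_T\|_k+\tn f_k\le(B_{k_1})^{-k_1}.$$
Then the solution $(\rho+r,v+u)$ of \eqref{transport}-\eqref{darcy} with $r(T)=r_T$ is smooth on $[0,T]$, and $\tn r_k+\tn u_k\le(B_{k_1})^{k_1}\ep_0$.
\end{lemma}

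Proof: The pair $(r,u)$ satisfies the system of lemma \ref{linear}(i) with $u^\circ=u$, $F=-f$ and
\begin{align*}
H=&-\big(\mu(\rho+r)-\mu(\rho)\big)u-\big(\mu(\rho+r)-\mu(\rho)-\mu'(\rho)r\big)v\\
&-\big(\beta(\rho+r)-\beta(\rho)-\beta'(\rho)r\big)e .
\end{align*}
Suppose that $\|r\|_k\le\ep_1\le1$ on $[t_0,T]$, and let $Y$ be the supremum of $\|r\|_k+\|u\|_k$ there. Then $\|H\|_k+\|u\|_k\|r\|_k\prec\ep_1Y$, so that $Y\le(B_C)^C(\ep_0+\ep_1Y)$. We choose $\ep_1=\frac12(B_C)^{-C}$ and obtain $Y\le2(B_C)^C\ep_0$. This is less than $\ep_1/2$ if $k_1$ is large. By continuity and proposition \ref{local}, the solution and the bound extend to $[0,T]$.

The norms $\|\partial_t^ir\|_{k-i}$ and $\|\partial_t^iu\|_{k-i}$ are estimated by induction on $i$, using the two equations, \eqref{prod} and lemma \ref{ell}. The only term of $\partial_t^iH$ that contains $\partial_t^iu$ carries the small factor $\mu(\rho+r)-\mu(\rho)$, and it is absorbed. q.e.d.

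\medskip
The second consequence lets us control all derivatives during the iteration with no loss in their order.

\begin{lemma}\label{apriori}
Let $\rho$ be an admissible solution on $[0,T]$ and $k\ge5$. Then
$$\tn\varrho_k+\tn v_k\le\Big(L+e^{K(\rho)}+\sup_t\|\varrho(t)\|_5+\|\varrho(T)\|_k\Big)^C .$$
\end{lemma}

Proof: Call $Q$ the quantity in parentheses. Then $Q^{-C}\le\Gamma/S\le Q^C$. Let $6\le j\le k$ and assume $\|\varrho\|_{j-1}\le Q^C$ on $[0,T]$. By lemma \ref{ell}, also $\|v\|_{j-1}\le Q^C$. For $|\al|=j$ the pair $(\partial^\al\varrho,\partial^\al v)$ solves \eqref{lin} with
\begin{equation}\label{deriv}
\begin{split}
F&=-\sum_{0<\al'<\al}\binom\al{\al'}\partial^{\al'}v\cdot\nabla\partial^{\al-\al'}\varrho-\sum_{\al'<\al}\binom\al{\al'}\partial^{\al'}v\cdot\nabla\partial^{\al-\al'}\rho_s,\\
H&=\mu(\rho)\partial^\al v+\g\,\partial^\al\varrho-\partial^\al\big(\mu(\rho)v+(\beta(\rho)-\beta(\rho_s))e\big).
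\end{split}
\end{equation}
The terms of the first sum with $|\al'|=1$ are bounded by $C|\nabla v||\nabla^j\varrho|$. In $H$ the derivatives of order $j$ of $v$ and $\varrho$ cancel. Every other term is a product of two factors, each with at most $j-1$ derivatives of the unknowns and with at most $j+1$ in total. Since $2(j-1)-(j+1)\ge2$, \eqref{prod} bounds these terms by $Q^C$. Lemma \ref{energy} gives $-E_j'\le C(\cK+L^{-1})E_j+Q^C$ for $E_j=\sum_{|\al|=j}\int a|\partial^\al\varrho|^2$. Hence $\|\varrho\|_j\le Q^C$, and by induction $\|\varrho\|_k+\|v\|_k\le Q^C$. The time derivatives follow from \eqref{transport}, \eqref{prod} and lemma \ref{ell} as before. q.e.d.

\section{Adding a wave}

\subsection{Waves along a trajectory}

A \emph{marked solution} is an admissible solution on $[0,T]$ together with a trajectory $X(t)$, $X'=v(X,t)$, such that $|X_d|\le y_*/2$. If $d=3$ we also require that $\rho$ be even in $x_2$ and that $X_2=0$. Let $\Pi\simeq\R^2$ be the plane spanned by $e_1$ and $e$. Along $X$ the vectors $\g$ and $\nabla\rho$ lie in $\Pi$, and $(\nabla v)^T$ maps $\Pi$ to itself.

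For $\xi\ne0$ let $\pi_\xi$ be the projection onto the vectors orthogonal to $\xi$, and put
$$m(\xi)=-\mu(\rho)^{-1}\pi_\xi\g .$$
A \emph{wave} is a solution $w:[0,T]\to\Pi\setminus\{0\}$ of
\begin{equation}\label{wave}
w'=-(\nabla v)^Tw-\big(m(w)\cdot\nabla\rho\big)w,
\end{equation}
with coefficients evaluated at $(X(t),t)$. Since $m$ is homogeneous of degree zero, a wave is a positive function times a solution of $\xi'=-(\nabla v)^T\xi$. Hence any nonzero value at one time determines a wave on all of $[0,T]$. The map $2\pi_w-I$ is an isometry, so that $2\pi_w\g\cdot\nabla\rho\ge-\cD$. It follows that
\begin{equation}\label{back}
|w(t)|\le e^{CK(\rho)}|w(t')|\qquad\text{for }t\le t' .
\end{equation}
We measure the deviation of the wave from the direction of $\g$ by
$$J(w)=\int_0^T\Big|\,w-|w|\frac{\g}{|\g|}\Big|\,dt .$$

Next we choose coordinates in which the viscosity disappears. Let $\g_*(t)$ be the value of $\g/\mu(\rho)$ at $(X(t),t)$, and define $\cC(t):\Pi\to\R^2$ by
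$$\cC\xi=\big(\det(\xi,\g_*),\ \xi\cdot\g_*\big).$$
This is a rotation multiplied by $|\g_*|\in[c,C]$, and it sends the direction of $\g$ to that of $(0,1)$. Along $X$ we put
$$G=\cC\nabla\rho,\qquad W=\cC w,\qquad N=\cC'\cC^{-1}-\cC(\nabla v)^T\cC^{-1}.$$
For $\xi\in\Pi$ we have
$$-m(w)\cdot\xi=\frac{\det(w,\g_*)\det(w,\xi)}{|w|^2}=\frac{W_1\det(W,\cC\xi)}{|W|^2}.$$
With $W^\perp=(-W_2,W_1)$ this gives
\begin{equation}\label{frame}
G'=NG,\qquad W'=NW+\frac{W_1\det(W,G)}{|W|^2}W,\qquad-\cC\big(m(w)\otimes w\big)^T\cC^{-1}=\frac{W_1}{|W|^2}W\otimes W^\perp .
\end{equation}
Also, $J(w)$ is comparable to $\int_0^T|W-|W|(0,1)|\,dt$.

We fix a smooth radial function $\chi$, supported in the unit ball, with $0\le\chi\le1=\chi(0)$. For $0<\delta<1$ we let $P=P_\delta$ be a smooth, odd, $2\pi$-periodic function with
$$P'(0)=1,\qquad-\delta\le P'\le1,\qquad|P^{(j)}|\le C_j\delta^{-j}.$$
For instance, take $P'(\theta)=(\chi(\theta e_1/\delta)-c\delta)/(1-c\delta)$ on $[-\pi,\pi]$, where $c\le1/\pi$ is chosen to make the mean zero.

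\begin{prop}\label{add}
There are integers $c_0\le c_5\le c_6\le\cdots$ with the following property. Let $(\rho,X)$ be a marked solution on $[0,T]$ with $\cN(\rho)\le L^{-2}/2$, and let $w$ be a wave. Let $B$ control $\rho$ and satisfy $B_0\ge e^{J(w)}+\sup|w|$. Put $\delta=B_0^{-5}$ and $\ell=(B_{c_0})^{-c_0}$. Suppose that, for some $k\ge5$,
\begin{equation}\label{large}
\la\ge(B_{c_k})^{4c_k}.
\end{equation}
Then the solution with final value (extended periodically when the domain is periodic)
\begin{equation}\label{final}
\rho^+(x,T)=\rho(x,T)+\frac{|w(T)|}\la\,\chi\Big(\frac{x-X(T)}\ell\Big)P\Big(\la\,\frac{w(T)}{|w(T)|}\cdot(x-X(T))\Big)
\end{equation}
is smooth on $[0,T]$. If $X^+$ is its trajectory with $X^+(T)=X(T)$, then:

(a) $\cN(\rho^+)\le\cN(\rho)+\la^{-1/2}$, $\ |X^+-X|\le\la^{-1/2}$ and $K(\rho^+)\le K(\rho)+C(1+J(w))$.

(b) $\rho^+-\rho=\rho^{\rm osc}+\rho^{\rm low}$, where $\rho^{\rm osc}(t)$ is supported within distance $\delta$ of $X(t)$, and
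$$\|\rho^{\rm osc}(t)\|_k\le\la^k|w(t)|,\qquad\|\rho^{\rm low}(t)\|_k\le\la^{-1}.$$

(c) $\la|\rho^+-\rho|+|\nabla(\rho^+-\rho)|\le(B_{c_k})^{c_k}$.

(d) The quantities $G^+,N^+$ attached to $(\rho^+,X^+)$ satisfy
$$\|G^+-G-W\|_{C^0[0,T]}+\Big\|N^+-N-\frac{W_1}{|W|^2}W\otimes W^\perp\Big\|_{C^1[0,T]}\le\la^{-1/2}.$$
\end{prop}

Notice that $\rho^+$ does not depend on $k$. If $d=3$ it is even in $x_2$, by uniqueness, and $X_2^+=0$.

The proof takes up the rest of the section. We use an expansion of order $M$, where $M$ depends only on $k$. Finitely many factors $(B_C)^C$ will appear, and $c_k$ is chosen last, so that each of them is at most $(B_{c_k})^{c_k}\le\la^{1/4}$.

\subsection{The phase}

Let $\psi$ be defined on $\R^d\times[0,T]$ by
$$D_t\psi=0,\qquad\psi(x,T)=\frac{w(T)}{|w(T)|}\cdot(x-X(T)).$$
Put $\xi=\nabla\psi$ and $\gamma=-m(\xi)\cdot\nabla\rho$. From $D_t\xi=-(\nabla v)^T\xi$ we get $e^{-K}\le|\xi|\le e^K$. When this equation is differentiated in $x$, the coefficients of the terms of highest order are bounded by $C|\nabla v|$. Gronwall's inequality and induction show that all spatial derivatives of $\xi$ are $\prec1$, and the equation gives the same for time derivatives. The same then holds for $m(\xi)$ and $\gamma$. By \eqref{wave},
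$$w(t)=A(t)\,\xi(X(t),t),\qquad A'=\gamma(X(t),t)A,\qquad 0<A\le B_0|w|\le B_0^2 .$$

The \emph{tube} is the set swept by the trajectories of $v$ that end in $\{|x-X(T)|\le\ell\}$. At time $t$ it lies within distance $\ell e^K$ of $X(t)$. We fix $c_0$ so large that $\ell e^K\le\delta$ and that, in the tube, $\xi$, $m(\xi)$, $\g$ and $\gamma$ differ by at most $\delta$ from their values at $X(t)$. Since $\delta\le L^{-5}$, the tube lies in the core, where $\Phi=0$, and it is disjoint from its periodic translates.

For a function $R(x,t,\theta)$ that is $2\pi$-periodic in $\theta$, we denote by $\bar R$ its mean in $\theta$, and we put $\tilde R=R-\bar R$ and $[R]=R(x,t,\la\psi(x,t))$. We say that $R$ is \emph{good} if
\begin{itemize}
\item $\tn{\bar R}_j\prec1$ for every $j$, and
\item $\tilde R$ is supported in the tube, and $\tilde R/A(t)$ and all its derivatives in $(x,t,\theta)$ are $\prec1$.
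\end{itemize}
The function $[\tilde R]$ is extended periodically when needed. Derivatives and products of good functions are good. Indeed $A$ and all the derivatives of $\log A$ are $\prec1$, and each term of a product that depends on $\theta$ contains a factor $\tilde R$. We may also multiply a good function by a function of $(x,t)$ that is $\prec1$ together with its derivatives.

\subsection{The expansion}

We look for an approximate solution of the form
\begin{align*}
\rho^a&=\rho+\sum_{j=1}^M\la^{-j}[R_j],\qquad\qquad p^\flat=p+\sum_{j=1}^M\la^{-j}\big(\bar q_j+\la^{-1}[\tilde q_j]\big),\\
v^\flat&=v+\sum_{j=1}^M\la^{-j}\big(\bar V_j+\la^{-1}\di[\Xi_j]\big).
\end{align*}
Here $\nabla\cdot\bar V_j=0$, and $\Xi_j$ is the antisymmetric matrix of mean zero in $\theta$ given by
$$\partial_\theta\Xi_j=|\xi|^{-2}(Z_j\otimes\xi-\xi\otimes Z_j),\qquad\text{where }Z_j\cdot\xi=0,\quad\bar Z_j=0 .$$
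The divergence is taken by rows. Thus $\nabla\cdot v^\flat=0$ exactly, and
$$v^\flat=v+\sum_{j=1}^{M+1}\la^{-j}[V_j],\qquad V_j=\bar V_j+Z_j+\di_x\Xi_{j-1},$$
where $R_j,\bar V_j,Z_j,\Xi_j,\tilde q_j$ are zero for $j=0$ and $j=M+1$. We take $\bar R_1$, $\bar V_1$ and $\bar q_1$ equal to zero, so that $\xi\cdot V_1=0$.

We expand $\mu(\rho^a)$ and $\beta(\rho^a)$ by Taylor's formula. The coefficient of $\la^{-j}$, $1\le j\le M$, vanishes in \eqref{darcy} and in \eqref{transport} when
\begin{align}
\mu V_j+R_j\g+\nabla\bar q_j+\xi\,\partial_\theta\tilde q_j+\nabla_x\tilde q_{j-1}&=H_j,\label{orderD}\\
D_tR_j+V_j\cdot\nabla\rho+(\xi\cdot\bar V_j)\partial_\theta R_1&=F_j.\label{orderT}
\end{align}
The term $H_j$ is a polynomial in $(R_i,V_i)_{i<j}$ without constant or linear part. Its coefficients are made of $v$ and of derivatives of $\mu$ and $\beta$ at $\rho$. The other source is
$$F_j=-\sum_{i=1}^{j-1}V_i\cdot\nabla_xR_{j-i}-\sum_{i=2}^{j-1}(\xi\cdot V_i)\partial_\theta R_{j+1-i}-(\xi\cdot\di_x\Xi_{j-1})\partial_\theta R_1 .$$
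Both involve only indices smaller than $j$, and $F_1=H_1=0$.

Put $Y_j=\tilde H_j-\mu\di_x\Xi_{j-1}-\nabla_x\tilde q_{j-1}$. The oscillating part of \eqref{orderD} is solved by
\begin{equation}\label{Zj}
Z_j=m(\xi)\tilde R_j+\mu^{-1}\pi_\xi Y_j,\qquad\partial_\theta\tilde q_j=|\xi|^{-2}\xi\cdot(Y_j-\tilde R_j\g).
\end{equation}
The oscillating part of \eqref{orderT} then reads
\begin{equation}\label{osc}
D_t\tilde R_j-\gamma\tilde R_j=\tilde F_j-(\xi\cdot\bar V_j)\partial_\theta R_1-\big(\mu^{-1}\pi_\xi Y_j+\di_x\Xi_{j-1}\big)\cdot\nabla\rho .
\end{equation}
The means of \eqref{orderD} and \eqref{orderT} say that $(\bar R_j,\bar V_j)$ solves \eqref{lin} with sources $\bar F_j$ and $\bar H_j$.

For $j=1$ we take
$$R_1=A(t)\chi_1(x,t)P(\theta),\qquad V_1=m(\xi)R_1,$$
where
$$D_t\chi_1=\big(\gamma(x,t)-\gamma(X(t),t)\big)\chi_1,\qquad\chi_1(x,T)=\chi\big((x-X(T))/\ell\big).$$
The coefficient is at most $\delta$ in the tube. Hence $0\le\chi_1\le2$ and $\chi_1(X(t),t)=1$. The derivatives of $\chi_1$ are $\prec1$ by the argument used for $\xi$, so $R_1$ and $V_1$ are good.

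Let $j\ge2$ and suppose that the terms of lower index are good. Then $F_j$, $H_j$ and $Y_j$ are good. We first find $(\bar R_j,\bar V_j)$, with $\bar R_j(T)=0$, from lemma \ref{linear}(ii); all their norms are $\prec1$. Next we solve \eqref{osc} with $\tilde R_j(T)=0$. The quotient $\tilde R_j/A$ satisfies the equation of $\chi_1$ with a source which is supported in the tube and is $\prec1$ with all its derivatives. Therefore $R_j$ is good, and by \eqref{Zj} so are $Z_j$, $\Xi_j$, $\tilde q_j$ and $V_j$.

By construction $\rho^a(T)$ is the function \eqref{final}. The errors that $(\rho^a,v^\flat,p^\flat)$ leaves in \eqref{transport} and \eqref{darcy} consist of good terms multiplied by $\la^{-j}$, $j\ge M+1$, and of Taylor remainders of order $M+1$ in $\rho^a-\rho$. Each derivative of a function $[R]$ costs at most one power of $\la$. Hence, for every $j$,
\begin{equation}\label{res}
\tn{\rho^a-\rho_s}_j+\tn{v^\flat}_j\prec\la^j,\qquad\tn{\text{errors}}_j\prec\la^{j-M-1}.
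\end{equation}

\subsection{The exact solution}

Let $k_1$ be given by lemma \ref{exact}. For $j\le k_1+1$ the two quantities in \eqref{res} are at most $\la^{j+1}$ and $\la^{j-M}$. Let $v^a$ be the true velocity of $\rho^a$ and $f^a$ its residual. We apply lemma \ref{ell} to $v^a-v^\flat$ and obtain
\begin{equation}\label{va}
\tn{v^a-v^\flat}_{k_1+1}+\tn{f^a}_{k_1}\le\la^{C_1-M},
\end{equation}
where $C_1$ depends on $k$ but not on $M$. We take $M\ge C_1+4$.

Let $\rho^*$ be any density whose velocity $v^*$ satisfies
\begin{equation}\label{close}
\tn{\rho^*-\rho^a}_k+\tn{v^*-v^\flat}_k\le\la^{-3}.
\end{equation}
This holds for $\rho^*=\rho^a$. Since $D_t\psi=0$, the expansion gives
\begin{equation}\label{lead}
\begin{gathered}
|\rho^*-\rho|+|v^*-v|+|(\partial_t+v^*\cdot\nabla)v^*-D_tv|\prec\la^{-1},\\
|\nabla\rho^*-\nabla\rho-\chi_1P'(\la\psi)A\xi|+|\nabla v^*-\nabla v-\chi_1P'(\la\psi)A\,m(\xi)\otimes\xi|\prec\la^{-1}.
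\end{gathered}
\end{equation}
If the residual of $\rho^*$ is $f^a$ or zero, it follows that $\cN(\rho^*)\le\cN(\rho)+\la^{-1/2}$, and $\rho^*$ is admissible.

Let us estimate $K(\rho^*)$. Write $n=\g/|\g|$ at $X(t)$. There we have
$$|m(w)||w|\le C|\pi_nw|\le C\big|w-|w|n\big|,\qquad|\g||w|-\g\cdot w\le C\big|w-|w|n\big| .$$
Replacing $\xi$, $m(\xi)$ and $\g$ by their values at $X(t)$ changes the leading terms of \eqref{lead}, and their contribution to $\cD$, by $O(\delta B_0^3)$. Where $P'<0$ those terms are themselves $O(\delta B_0^3)$, because $P'\ge-\delta$. The function $z\mapsto|\g||z|-\g\cdot z$ is subadditive and positively homogeneous. Therefore
$$\cK^*(t)\le\cK(t)+C\big|w-|w|n\big|+C\delta B_0^3+\la^{-1/2}.$$
Since $T\le B_0$, integration gives $K(\rho^*)\le K(\rho)+C(1+J(w))$.

In particular $e^{K(\rho^a)}\prec1$, and $\rho^a$ is controlled by a sequence $B'$ with $B'_{k_1}\le\la^{k_1+2}$. We now fix $M\ge C_1+k_1(k_1+2)+4$. By \eqref{va}, lemma \ref{exact} applies to $\rho^a$ with $r_T=0$. It shows that $\rho^+$ is smooth on $[0,T]$ and satisfies \eqref{close}. The bounds for $\cN$ and $K$ in (a) follow, and (c) follows from \eqref{lead}.

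For (b) we put $\rho^{\rm osc}=\sum_j\la^{-j}[\tilde R_j]$. Its norm at time $t$ is $\prec\la^{k-1}A(t)\prec\la^{k-1}|w(t)|$. The rest is $\sum_{j\ge2}\la^{-j}\bar R_j+\rho^+-\rho^a$, whose norm is $\prec\la^{-2}$.

\subsection{The new trajectory}

Let $z=X^+-X$, $\vartheta(t)=\la\psi(X^+(t),t)$ and $u=v^+-v^\flat$. By \eqref{close}, the derivatives in $(x,t)$ of $u$ of order at most three are $\prec\la^{-3}$. We have $z(T)=0$, $\vartheta(T)=0$ and
\begin{align*}
z'&=v(X+z,t)-v(X,t)+\sum_{j\ge1}\la^{-j}V_j(X+z,t,\vartheta)+u(X+z,t),\\
\vartheta'&=\sum_{j\ge2}\la^{1-j}(\xi\cdot V_j)(X+z,t,\vartheta)+\la(\xi\cdot u)(X+z,t).
\end{align*}
The second sum starts at $j=2$ because $\xi\cdot V_1=0$. Gronwall's inequality gives $|z|+|\vartheta|\prec\la^{-1}$. Using the equations and differentiating them once, we get $\|z\|_{C^2}+\|\vartheta\|_{C^2}\prec\la^{-1}$.

Since $P(0)=0$, the density has the same constant value along $X^+$ as along $X$. We now evaluate the expansion at $(X+z,t,\vartheta)$ and use $\chi_1(X,t)=P'(0)=1$. The result is
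\begin{gather*}
\|\g_*^+-\g_*\|_{C^2}+\|\nabla\rho^+(X^+)-\nabla\rho(X)-w\|_{C^0}\prec\la^{-1},\\
\|\nabla v^+(X^+)-\nabla v(X)-m(w)\otimes w\|_{C^1}\prec\la^{-1}.
\end{gather*}
Together with \eqref{frame} this proves (d), and the proof of proposition \ref{add} is complete. q.e.d.

\section{The evolution of the gradients along the trajectory}

This section deals only with the ordinary differential equations \eqref{frame}. A \emph{scale} is a triple $(t_0,\tau,\phi)$ with $\tau>0$ and $0<\phi<1$. To it we associate
$$b=\frac1{\tau\phi^2},\qquad s=\frac{t-t_0}\tau,\qquad\Delta=\begin{pmatrix}\phi&0\\0&1\end{pmatrix},$$
and the scaled quantities
$$\hat G=b^{-1}\Delta^{-1}G,\qquad\hat W=b^{-1}\Delta^{-1}W,\qquad\hat N=\tau\Delta^{-1}N\Delta .$$
Thus $b$ is the size of the gradient, $\phi$ is its tilt and $\tau$ is the unit of time. With primes denoting $d/ds$, the equations \eqref{frame} become
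\begin{equation}\label{scaled}
\hat G'=\hat N\hat G,\qquad\hat W'=\hat N\hat W+\frac{\hat W_1\det(\hat W,\hat G)}{\phi^2\hat W_1^2+\hat W_2^2}\,\hat W .
\end{equation}
Proposition \ref{add}(d) becomes
\begin{equation}\label{update}
\hat G^+=\hat G+\hat W+\text{error},\qquad\hat N^+=\hat N+\frac{\hat W_1}{\phi^2\hat W_1^2+\hat W_2^2}\,\hat W\otimes\hat W^\perp+\text{error},
\end{equation}
where the errors are at most $C(1+\tau)^2\phi^{-1}\la^{-1/2}$, in $C^0$ and in $C^1$ respectively. Matrices and vectors are measured here by their largest entry.

The fixed point of our renormalization is
$$N_*(s)=\begin{pmatrix}-s^2&1+s^3\\-s&s^2\end{pmatrix},\qquad G_*(s)=(s,1).$$
Let $\eta>0$ be a small absolute constant, which will be fixed in lemma \ref{amplify}. We say that a marked solution on $[0,T]$ is \emph{standard} at the scale $(t_0,\tau,\phi)$ if $t_0\ge2\tau$, $T=t_0+2\tau$, and
$$\|\hat N-N_*\|_{C^1[-2,2]}+\|\hat G-G_*\|_{C^0[-2,2]}\le\eta .$$
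The first lemma shows that a strong wave which crosses the direction of $\g$ creates a standard solution.

\begin{lemma}\label{zoom}
Let a marked solution be given. Suppose that, at some scale, the interval $|s-s_1|\le1/2$ lies in its domain, that $\|\hat N\|_{C^1}+\|\hat G\|_{C^0}\le100$ there, and that $\nu:=\hat N_{12}(s_1)\in[1/4,4]$. Define a new scale by
\begin{equation}\label{newscale}
t^+=t_0+s_1\tau,\qquad\tau^+=\nu^{-1}\phi^{1/10}\tau,\qquad\phi^+=\phi^{11/10},\qquad\text{so that}\quad b^+=\nu\phi^{-3/10}b .
\end{equation}
Let $W$ be the wave with $W(t^+)=(0,b^+)$. Suppose that $(\rho^+,X^+)$ is a marked solution on $[0,t^++2\tau^+]$ which satisfies proposition \ref{add}(d), with $(1+\tau)^2\la^{-1/2}\le\phi^3$. If $\phi$ is smaller than an absolute constant, then $(\rho^+,X^+)$ is standard at the new scale.
\end{lemma}

Proof: Let $\omega=\tau^+/\tau$, so that $\phi^+=\nu\omega\phi$ and $b/b^+=\nu^2\omega^3$. The new time variable $s^+$ is given by $s=s_1+\omega s^+$. Below, $O(\omega)$ refers to the norm of $C^1[-2,2]$ in the variable $s^+$.

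The function $Y=(b/b^+)\hat W$ solves the second equation of \eqref{scaled}, with $Y(s_1)=(0,1)$. Near that value the right hand side is bounded in $C^1$ as a function of $(s,Y)$. Hence $Y$ is bounded in $C^2$ near $s_1$, and $Y_1'(s_1)=\nu$. At the new scale the wave is therefore
$$\Big(\frac{Y_1}{\nu\omega},\,Y_2\Big)=(s^+,1)+O(\omega).$$
At the same scale the old gradient is $(\nu\omega^2\hat G_1,\nu^2\omega^3\hat G_2)=O(\omega)$, and the old matrix is
$$\begin{pmatrix}\omega\hat N_{11}&\hat N_{12}/\nu\\ \nu\omega^2\hat N_{21}&\omega\hat N_{22}\end{pmatrix}=\begin{pmatrix}0&1\\0&0\end{pmatrix}+O(\omega).$$
We apply \eqref{update} at the new scale, where the errors are $O(\phi)$. The new gradient is $G_*(s^+)$ up to a uniform error $C\omega$, and the new matrix is
$$\begin{pmatrix}0&1\\0&0\end{pmatrix}+s^+\,(s^+,1)\otimes(-1,s^+)+O(\omega)=N_*(s^+)+O(\omega).$$
Since $\omega\le4\phi^{1/10}$, the lemma follows. q.e.d.

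\medskip
The second lemma shows that a standard solution can produce such a wave from an extremely small one.

\begin{lemma}\label{amplify}
Let a marked solution be standard at the scale $(t_0,\tau,\phi)$, with $\eta$ and $\phi$ small. There are $s_0\in[-\eta,\eta]$ and $s_1\in[1,3/2]$ such that the hypotheses on $\hat N$ and $\hat G$ in lemma \ref{zoom} hold at $s_1$, and the wave of that lemma satisfies
\begin{equation}\label{gain}
|W(t_0+s_0\tau)|\le Cb^+\exp(-c\phi^{-3/2}).
\end{equation}
Moreover, on the interval $I=[t_0+s_0\tau,\,t_0+2\tau]$,
$$|W|\le Cb^+,\qquad|G+W|\ge c\,b\phi,\qquad\int_I\big|W-|W|(0,1)\big|\,dt\le C\phi^{-13/10}.$$
\end{lemma}

Proof: The entry $\hat N_{21}$ is within $\eta$ of $-s$ in $C^1$. So it has a zero $s_0\in[-\eta,\eta]$, and
$$-2(s-s_0)\le\hat N_{21}(s)\le0\qquad\text{for }s\ge s_0 .$$
Let $(x,y)$ solve $(x,y)'=\hat N(x,y)$ with value $(-1,0)$ at $s_0$. For the matrix $N_*$ and $s_0=0$ the solution is $(s^3/2-1,\,s^2/2)$, as one checks directly. By Gronwall's inequality, on $[-2,2]$ we have
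$$x=\frac{s^3}2-1+O(\eta),\qquad y=\frac{s^2}2+O(\eta),\qquad\det\big((x,y),\hat G\big)=-1+O(\eta).$$
We fix $\eta$ small enough for the following. The function $x$ has a zero $s_1=2^{1/3}+O(\eta)$, at which $\nu=3+O(\eta)$. On $[1,2]$ we have $y\ge1/3$. On $[s_0,1]$ we have $-2\le x\le-1/3$, so that $0\le y'-\hat N_{22}y\le4(s-s_0)$, and hence
$$0\le y\le C(s-s_0)^2\qquad\text{on }[s_0,1].$$

The wave is $\hat W=\hat A(s)\,(x,y)$, where
$$\hat A(s_1)=\frac{b^+}{b\,y(s_1)},\qquad\frac{\hat A'}{\hat A}=\frac{x\det((x,y),\hat G)}{\phi^2x^2+y^2}.$$
This rate is bounded on $[1,2]$ and positive on $[s_0,1]$. On $[s_0,s_0+\phi^{1/2}]$ we have $y\le C\phi$, and there the rate is at least $c\phi^{-2}$. It follows that $0<\hat A\le Cb^+/b$ on $[s_0,2]$ and that $\hat A(s_0)\le C(b^+/b)\exp(-c\phi^{-3/2})$. Since $W=b\hat A\,(\phi x,y)$, we obtain \eqref{gain} and $|W|\le Cb^+$.

On $I$ we have $W_2\ge0$, so that $|W-|W|(0,1)|\le2|W_1|\le Cb^+\phi$. The integral over $I$ is thus at most
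$$Cb^+\phi\tau=C\,\frac{b^+}{b\,\phi}\le C\phi^{-13/10}.$$
Finally, $W$ is parallel to $(\phi x,y)$, so that
$$|G+W|\ge\frac{|\det((\phi x,y),G)|}{|(\phi x,y)|}\ge c\,b\phi .$$
q.e.d.

\section{Iteration and passage to the limit}

Let $\ep$ be small. For $n\ge-1$ we put
$$\phi_0=(2\log1/\ep)^{-11/14},\qquad\phi_n=\phi_0^{(11/10)^n},\qquad\la_n=\exp(\phi_n^{-7/5}).$$
Then $\la_{-1}=\ep^{-2}$. The first scale and the parameter $L$ are
$$b_0=-\frac{\sigma_s(0)}{\mu(\rho_s(0))}>0,\qquad\tau_0=\frac1{b_0\phi_0^2},\qquad t_0=\phi_0^{-3/2}\tau_0,\qquad L=T_{-1}=T_0=t_0+2\tau_0 .$$
In particular $L\le C\phi_0^{-7/2}\le(\log1/\ep)^3$.

We start from $\rho_{-1}=\rho_s$ and $X_{-1}=0$. The marked solution $(\rho_{n+1},X_{n+1})$ will be obtained by restricting $(\rho_n,X_n)$ to an interval $[0,T_{n+1}]$ and adding a wave $w_n$ with frequency $\la_n$. The waves will satisfy
\begin{equation}\label{waves}
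\sup|w_n|\le\phi_n^{-5},\qquad J(w_n)\le C\phi_n^{-13/10},\qquad|w_n(t)|\le\exp(-c\phi_n^{-3/2})\ \text{ for }0\le t\le t_n^\flat,
\end{equation}
for certain times $t_n^\flat\ge0$. No constant in this section depends on $n$ or $\ep$. The next two subsections are the two halves of one induction.

\subsection{The frequencies are large enough}

Suppose that $\rho_{-1},\dots,\rho_n$ have been constructed, and that $w_{-1},\dots,w_n$ satisfy the first two bounds in \eqref{waves}. By proposition \ref{add}(a), for $\ep$ small and $i\le n$,
\begin{equation}\label{small}
\cN(\rho_i)+\sup|X_i|\le2\sum_{l\ge-1}\la_l^{-1/2}\le4\ep\le\tfrac12L^{-2},\qquad K(\rho_i)\le C\phi_i^{-13/10}.
\end{equation}
These bounds use only the waves $w_l$ with $l<i$.

For $j\ge5$ let $\cM_{i,j}=\log(2+\tn{\rho_i-\rho_s}_j+\tn{v_i}_j)$. At step $i<n$ the numbers $\ell^{-1}$, $\delta^{-1}$ and $|w_i|$ were at most $\la_i$. So the term added in \eqref{final} has norm $\|\cdot\|_j$ at most $\la_i^{C_j}$. Proposition \ref{add}(b) gives $\|\rho_{i+1}-\rho_i\|_5\le\la_i^6$ at all times. Lemma \ref{apriori} then yields
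$$\cM_{i+1,j}\le C_j\big(\cM_{i,j}+\phi_i^{-7/5}\big).$$
We have $\phi_i^{-7/5}=\phi_{i+1}^{-14/11}\le\phi_{i+1}^{-13/10}$. Hence the numbers $a_i=\phi_i^{13/10}\cM_{i,j}$ satisfy $a_{-1}\le1$ and
$$a_{i+1}\le C_j\big(\phi_i^{13/100}a_i+1\big).$$
Since $\phi_i\to0$ uniformly for $\phi_0\le1/2$, they are bounded by a constant that depends only on $j$.

At step $n$ we use the sequence
$$B^{(n)}_j=L+\phi_n^{-5}+e^{K(\rho_n)}+e^{J(w_n)}+\tn{\rho_n-\rho_s}_j+\tn{v_n}_j .$$
What we have shown implies
\begin{equation}\label{Bn}
\log B_j^{(n)}\le C_j\phi_n^{-13/10}=C_j\phi_n^{1/10}\log\la_n\qquad\text{for all }j .
\end{equation}
Thus \eqref{large} holds at order $j$ as soon as $\phi_n$ is smaller than a constant depending on $j$. For small $\ep$ it holds at the orders $5,\dots,k$ for every $n$, and at any other order for all large $n$. In particular $\rho_{n+1}$ exists, and by (a) it is a marked solution. Decreasing $\ep$ we may also assume that $(1+L)^2\la_n^{-1/2}\le\phi_{n+1}^4$ for all $n\ge-1$.

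\subsection{The choice of the waves}

\emph{The wave $w_{-1}$.} At the scale $(t_0,\tau_0,\phi_0)$ the front has $\hat N=0$ and $\hat G=(0,1)$, and $s$ ranges over $[-\phi_0^{-3/2},2]$. By \eqref{scaled},
$$\hat W=\Lambda(s)\,(1,1),\qquad\Lambda(s)=\tfrac12e^{\gamma_0s},\qquad\gamma_0=(1+\phi_0^2)^{-1},$$
is a wave. It is bounded, and $J\le Cb_0\phi_0\tau_0=C/\phi_0$. So it satisfies \eqref{waves} with $t^\flat_{-1}=0$. Adding it on $[0,T_0]$ we obtain $\rho_0$.

\emph{The wave $w_0$.} By \eqref{update}, at the same scale $\rho_0$ has
$$\hat N=\gamma_0\Lambda\begin{pmatrix}-1&1\\-1&1\end{pmatrix}+O(\phi_0^3),\qquad\hat G=(\Lambda,1+\Lambda)+O(\phi_0^3).$$
Lemma \ref{zoom} applies with $s_1=0$ and $\nu$ close to $1/2$. It defines the scale $(t_1,\tau_1,\phi_1)$, the time $T_1=t_1+2\tau_1$ and the wave $w_0$. Since $\int|\hat N|ds\le C$, the solution of $(x,y)'=\hat N(x,y)$ with value $(0,1)$ at $s=0$ satisfies, on the whole interval,
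$$(x,y)=\big(\Lambda-\tfrac12,\,\Lambda+\tfrac12\big)+O(\phi_0),\qquad\det\big((x,y),\hat G\big)=-\tfrac12+O(\phi_0).$$
We have $\hat W=\hat A\,(x,y)$ with $\hat A(0)=b_1/b_0$. By \eqref{scaled} the rate $\hat A'/\hat A$ is bounded, and it is at least $c>0$ for $s\le-1$. Hence $0<\hat A\le C(b_1/b_0)e^{cs}$. Since $y>0$, we get
$$J(w_0)\le Cb_1\phi_0\tau_0\le C\phi_0^{-13/10},$$
and \eqref{waves} holds with $t_0^\flat=0$. By lemma \ref{zoom}, $\rho_1$ is standard at the scale $(t_1,\tau_1,\phi_1)$.

\emph{The waves $w_n$, $n\ge1$.} Let $\rho_n$ be standard at the scale $(t_n,\tau_n,\phi_n)$. Lemmas \ref{amplify} and \ref{zoom} define the next scale, the time $T_{n+1}=t_{n+1}+2\tau_{n+1}$ and the wave $w_n$. We put $t_n^\flat=t_n+s_0\tau_n$. From \eqref{newscale} we get, by induction,
\begin{equation}\label{scales}
\tau_{n+1}\le\tau_n/10,\qquad b_{n+1}\le\phi_{n+1}^{-4},\qquad b_{n+1}\phi_{n+1}\ge2b_n\phi_n\qquad(n\ge0).
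\end{equation}
For $t\le t_n^\flat$, the estimates \eqref{back}, \eqref{gain} and \eqref{small} give
$$|w_n(t)|\le Cb_{n+1}\exp\big(C\phi_n^{-13/10}-c\phi_n^{-3/2}\big)\le\exp\big(-\tfrac c2\phi_n^{-3/2}\big).$$
These times contribute at most $1$ to $J(w_n)$, and the later ones are covered by lemma \ref{amplify}. Therefore \eqref{waves} holds, and $\rho_{n+1}$ is standard by lemma \ref{zoom}. This closes the induction.

\subsection{Proof of theorem \ref{main}}

For $n\ge1$ we have $t_n+\tau_n\le t_{n+1}\le t_n+\frac32\tau_n$. By \eqref{scales} the times $t_n^\flat$ increase, and the times $T_n$ decrease, to a common limit $T_*\le L$.

Fix $j\ge5$. Proposition \ref{add}(b), \eqref{waves} and \eqref{Bn} give
\begin{equation}\label{incr}
\|\rho_{n+1}(t)-\rho_n(t)\|_j\le\exp\big(j\phi_n^{-7/5}-c\phi_n^{-3/2}\big)+\la_n^{-1}\le2\la_n^{-1}\qquad\text{for }t\le t_n^\flat .
\end{equation}
This holds for all large $n$, and for all $n\ge-1$ when $j\le k$. So $\rho_n-\rho_s$ converges in $C([0,T];H^j)$ for every $T<T_*$ and every $j$. By lemma \ref{ell} the velocities converge too. The limit $\rho$ solves \eqref{transport}-\eqref{darcy} on $[0,T_*)$, and the equations show that it is smooth in time. Passing from the period $h$ to the period $2\pi$ multiplies the norms by at most $CL^3$, and therefore
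$$\|\rho(0)-\rho_s\|_{H^k(\Omega)}\le CL^3\la_{-1}^{-1}=CL^3\ep^2\le\ep .$$

Let $n\ge1$ and $t\in[t_n^\flat,t_{n+1}^\flat]$. By \eqref{incr}, $\|\nabla(\rho-\rho_{n+1})(t)\|_{L^\infty}\le1$. Proposition \ref{add}(d) and lemma \ref{amplify} then give
$$|\nabla\rho(X_{n+1}(t),t)|\ge c\,b_n\phi_n-C .$$
By \eqref{scales} we conclude that $\|\nabla\rho(t)\|_{L^\infty}\to\infty$ as $t\to T_*$. Since
$$\|\nabla\rho(t)\|_{L^\infty}\le\|\nabla\rho(0)\|_{L^\infty}\exp\int_0^t\|\nabla v\|_{L^\infty}dt',$$
the integral of $\|\nabla v\|_{L^\infty}$ diverges.

Interpolating in proposition \ref{add}(c), with $k=5$, and using \eqref{Bn}, we find on $[0,T_*]$
$$\|\rho_{n+1}-\rho_n\|_{C^\al}\le C\exp(C\phi_n^{-13/10})\la_n^{\al-1}\le C_\al\la_n^{-3(1-\al)/4}.$$
The sum over $n$ is at most $C_\al\la_{-1}^{-(1-\al)/2}=C_\al\ep^{1-\al}$.

Next, $\rho_s'(0)\ne0$, so $\rho_s(0)$ is an interior point of the range of $\rho_s$. At the points where \eqref{final} changes the density, the new values are within $CL^{-2}$ of $\rho_s(0)$, by \eqref{small}. The range is preserved by transport. By induction each $\rho_n$ lies between $\inf\rho_s$ and $\sup\rho_s$, and then so does $\rho$.

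Finally, the curves $X_n$ converge uniformly on $[0,T_*]$ to a continuous curve. Let $X_*$ be its end point and consider a neighborhood of $X_*$. The radii $\delta$ tend to zero. So, for $t$ close to $T_*$, all but finitely many of the terms $\rho^{\rm osc}$ are supported in that neighborhood. The terms $\rho^{\rm low}$ are summable in each $H^j$, uniformly on $[0,T_*]$. Hence all derivatives of $\rho$ stay bounded away from $X_*$. In case I this point has finitely many translates in $\Omega$, and in case II it is the only singular point. q.e.d.

\subsection{Proof of theorem \ref{life}}

The upper bound is theorem \ref{main}. The bound $T(\ep)\ge c\log(1/\ep)$ follows from proposition \ref{local}.

Suppose now that $\sigma_s\ge0$ everywhere. The change $(t,v,p,\beta)\mapsto(L-t,-v,-p,-\beta)$ preserves \eqref{transport}-\eqref{darcy} and reverses the sign of $\sigma_s$. We are then in case II, with empty core. The front is admissible on $[0,L]$, has $K=0$, and is controlled by the constant sequence $B_j=L+1$. By lemma \ref{exact} with $k=5$, the solution exists on all of $[0,L]$ provided that $C\ep\le(L+1)^{-k_1}$. This allows $L=\ep^{-c}$. q.e.d.

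\section{Appendix}

We give the proof of proposition \ref{local}. Lemma \ref{ell} uses no sign condition, and it holds with $\Phi=0$ on any of our domains. It gives $\|v\|_{H^j}\le C(\|\varrho\|_{H^j})\|\varrho\|_{H^j}$ for $j\ge3$. For two densities $\rho^1,\rho^2$ we have
$$\mu(\rho^1)(v^1-v^2)+\nabla q=-\big(\mu(\rho^1)-\mu(\rho^2)\big)v^2-\big(\beta(\rho^1)-\beta(\rho^2)\big)e,$$
and hence
$$\|v^1-v^2\|_{L^2}\le C(1+\|v^2\|_{L^\infty})\|\rho^1-\rho^2\|_{L^2}.$$
By the energy estimates for linear transport equations, the iteration
$$\partial_t\varrho^{i+1}+v^i\cdot\nabla\varrho^{i+1}=-v^i\cdot\nabla\rho_s$$
is bounded in $H^j$, $j\ge5$, and contracts in $L^2$, on a two-sided time interval that depends only on the $H^j$ norm of the datum. This gives existence and uniqueness, and the same estimates give the inequality for $\frac d{dt}\|\varrho\|_{H^5}^2$.

For $j\ge6$, the identities \eqref{deriv} and the unweighted $L^2$ estimate for \eqref{lin} yield
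$$\Big|\frac d{dt}\|\varrho\|_{H^j}^2\Big|\le C(\|\varrho\|_{H^{j-1}})\big(1+\|\varrho\|_{H^j}^2\big).$$
By induction on $j$, every Sobolev norm remains finite as long as the $H^5$ norm is bounded. Smoothness in time follows from the equations. q.e.d.

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu. Extending the C\'ordoba-Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing. arXiv:2609.16470, 2026.

\bibitem{BMN} S. A. Banihashemi, S. Mohammadkhani and H. Q. Nguyen. Sharp stability and instability of stratified steady states for the incompressible porous media equation. arXiv:2609.37397, 2026.

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez. Rayleigh-Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175, 909-948, 2012.

\bibitem{CCG} A. C\'ordoba, D. C\'ordoba and F. Gancedo. Interface evolution: the Hele-Shaw and Muskat problems. \emph{Ann. of Math.} 173, 477-542, 2011.

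\bibitem{CGO} D. C\'ordoba, F. Gancedo and R. Orive. Analytical behavior of two-dimensional incompressible flow in porous media. \emph{J. Math. Phys.} 48, 065206, 2007.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa. Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source. arXiv:2410.22920, 2024.

\bibitem{Dai} M. Dai. Finite-time blowup for 2D unforced IPM. arXiv:2610.06712, 2026.

\bibitem{Dumore} J. M. Dumor\'e. Stability considerations in downward miscible displacements. \emph{Soc. Pet. Eng. J.} 4, 356-362, 1964.

\bibitem{Elgindi} T. M. Elgindi. On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation. \emph{Arch. Ration. Mech. Anal.} 225, 573-599, 2017.

\bibitem{HM} D. Holliday and M. E. McIntyre. On potential energy density in an incompressible, stratified fluid. \emph{J. Fluid Mech.} 107, 221-225, 1981.

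\bibitem{Homsy} G. M. Homsy. Viscous fingering in porous media. \emph{Annu. Rev. Fluid Mech.} 19, 271-311, 1987.

\bibitem{KY} A. Kiselev and Y. Yao. Small scale formations in the incompressible porous media equation. \emph{Arch. Ration. Mech. Anal.} 247, Paper No. 1, 2023.

\bibitem{LH} A. Lifschitz and E. Hameiri. Local stability conditions in fluid dynamics. \emph{Phys. Fluids A} 3, 2644-2651, 1991.

\bibitem{Muskat} M. Muskat. \emph{The flow of homogeneous fluids through porous media.} New York, 1937.

\bibitem{OAI} OpenAI. Finite time blowup for the Euler equation. Preprint, 2026. See also the exposition by F. Zheng, arXiv:2610.02509.

\bibitem{ST} P. G. Saffman and G. I. Taylor. The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid. \emph{Proc. R. Soc. London Ser. A} 245, 312-329, 1958.

\bibitem{SCH} M. Siegel, R. Caflisch and S. Howison. Global existence, singular solutions, and ill-posedness for the Muskat problem. \emph{Comm. Pure Appl. Math.} 57, 1374-1411, 2004.

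\bibitem{Zheng} F. Zheng. Finite-time blowup of the IPM equation from smooth initial data without forcing. arXiv:2610.06544, 2026.

\end{thebibliography}
\end{document}
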